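\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\br}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{{\rm h}}
\newcommand{\Op}{{\rm Op}_{\rm h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\CH}{\mathcal H}
\newcommand{\CB}{\mathcal B}
\newcommand{\CW}{\mathcal W}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[Subconvexity with a saving linear in the rank]{Subconvexity for Gan--Gross--Prasad periods with a saving linear in the rank}
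\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound periods of tempered automorphic representations $\pi,\sigma$ of anisotropic pairs $SO(n+1)\supset SO(n)$ and $U(n+1)\supset U(n)$. If the spectral parameters of $\sigma$ have size $T$ and those of $\pi$ are $O(T^{1-1/n})$, we improve the convexity bound by a factor $T^{cn}$, with $c>0$ absolute. For unitary groups this gives $L(1/2)\ll C^{1/4-1/(112n)+\eps}$, where the known saving was about $1/(8n^5)$. The proof uses neither Hecke operators nor Ratner's theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Estimates of automorphic periods}

Many central values of $L$-functions are squares of periods of automorphic functions. Positivity of Hermitian forms bounds such periods very generally \cite{BR1}, and the bound typically matches the convexity bound for the $L$-function. P.~Nelson and A.~Venkatesh \cite{NV} showed that going further in high rank is a question about the mass of automorphic kernels near certain subvarieties of coadjoint orbits. A.~Reznikov \cite{Re} conjectured sharp bounds for this mass on shrinking balls, with subconvexity as an intended application. In this paper we obtain that application unconditionally for Gan--Gross--Prasad periods, with a saving which grows with the rank.

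\subsubsection{Gan--Gross--Prasad pairs}
Let $F$ be a totally real field with a chosen real place $\infty$. Let $E$ be $F$ (the orthogonal case) or a quadratic extension of $F$ (the unitary case). Let $\mathbf V$ be an \emph{anisotropic} quadratic or Hermitian space of dimension $n+1$ over $E$, definite at the other real places. We take $n\ge2$ in the orthogonal case and $n\ge1$ in the unitary case. Fix $0\neq w_0\in\mathbf V$. Let $\mathbf G$ be $SO(\mathbf V)$ or $U(\mathbf V)$, and let $\mathbf H$ be the stabilizer of $w_0$.

We write $V,G,H$ for the points over $F_\infty=\br$. Thus $G$ is a real special orthogonal group, a real unitary group, or $GL_{n+1}(\br)$. Let $\G\subset\mathbf G(F)$ be any arithmetic subgroup, not necessarily congruence, and put $\G_H=\G\cap H$. The spaces $X=\G\backslash G$ and $Y=\G_H\backslash H$ are compact. We use the following integers, of which $\rho$ is the rank of $G$ and $d$ is the number of positive roots.
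\[
\begin{array}{l|cccc}
 & m&\ell&\rho&d\\ \hline
\text{unitary} & n+1& n& n+1& n(n+1)/2\\
\text{orthogonal, $n$ even} & n/2 & 2m& m& m^2\\
\text{orthogonal, $n$ odd} & (n-1)/2& 2m& m+1& m(m+1)
\end{array}
\]
In all cases $2d=\ell\rho$ and $\dim G=2d+\rho$.

\subsubsection{Branching coefficients}
Let $\pi\subset L^2(X)$ and $\sigma\subset L^2(Y)$ be irreducible tempered subrepresentations. Denote by $\phi_v$ the automorphic function given by a smooth vector $v\in\pi$. The relative character
\[
\CH_\sigma(v\otimes\bar v)=\sum_{\varphi}\int_H\langle uv,v\rangle\langle\varphi,u\varphi\rangle\,du ,
\]
with $\varphi$ running over an orthonormal basis of $\sigma$, is an $H$-invariant Hermitian form on $\pi$. When it is non-zero, multiplicity one \cite{SZ} defines a number $\CL(\pi,\sigma)\ge0$ by
\begin{equation}\label{def-L}
\|{\rm pr}_\sigma(\phi_v|_Y)\|^2=\CL(\pi,\sigma)\,\CH_\sigma(v\otimes\bar v);
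\end{equation}
see \cite[\S1.4, \S18]{NV}.

We identify $\fg={\rm Lie}(G)$ with its dual by the trace form. The Orbit Method attaches to $\pi$ a finite union of orbits $\CO_\pi\subset\fg$. The \emph{parameters} of $\pi$ are the eigenvalues of an element of $\CO_\pi$ in the standard representation. For an odd orthogonal group we discard the one eigenvalue that is forced to be zero. The same applies to $\sigma$. For $\xi\in\fg$ let $\xi_H$ be its compression to $w_0^\perp$, and put
\[
\CO_{\pi,\sigma}=\{\xi\in\CO_\pi:\ \xi_H\in\CO_\sigma\}.
\]

{\bf Assumptions.} We fix $c_1>0$ and assume:
\begin{enumerate}
\item[(A1)] $\CO_{\pi,\sigma}\ne\emptyset$, that is, the pair is orbit-distinguished as in \cite{NV}, \cite{Ne};
\item[(A2)] all parameters of $\sigma$ have absolute value in $[c_1T,T]$.
\end{enumerate}
We denote by $T_\pi\geq1$ an upper bound for the absolute values of the parameters of $\pi$. If $T_\pi=o(T)$, the associated $L$-function has conductor $C\asymp T^{4d}$, and the convexity bound is $\CL(\pi,\sigma)\ll T^d$.

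\subsection{Bounds for branching coefficients}
Two results are known in arbitrary rank in this aspect. Both are stated adelically in the sources, under local conditions which we do not repeat.

\begin{theorem}[\cite{NV}]\label{NV-thm}
For fixed $\pi$ one has $\CL(\pi,\sigma)=o(T^d)$.
\end{theorem}

This comes from an asymptotic formula for the sum of $\CL(\pi,\sigma)$ over a family of size $T^d$. The proof uses Ratner's theorem and gives no rate.

\begin{theorem}[\cite{Ne}]\label{Ne-thm}
In the unitary case, for everywhere tempered Hecke eigenforms and in the absence of conductor dropping, $\CL(\pi,\sigma)\ll T^{d-\delta_n+\eps}$, where
\[
\delta_n^{-1}=(4(n+1)^2-2n+1)(n+1)+2 .
\]
\end{theorem}

The proof is by amplification; see \cite{Ma}, \cite{HN} for other aspects. The saving $\delta_n$ decays like $n^{-3}$. For orthogonal groups of general rank we are not aware of a published power saving in the spectral aspect. Our main result is the following.

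\begin{theorem}\label{main-thm}
Let $\eps>0$. Assume (A1), (A2) and $T_\pi\le T^{1-\eps}$. For $T$ large enough, $\CH_\sigma\neq0$ and
\[
\CL(\pi,\sigma)\ll T^d\Big(T^{-m/56+\eps}+(T_\pi/T)^{\ell m/20}\Big).
\]
In particular, if $T_\pi\ll T^{1-1/n}$, for instance if $\pi$ is fixed, then
\[
\CL(\pi,\sigma)\ll T^{\,d-m/56+\eps}.
\]
The implied constant in the first bound depends only on $\mathbf V,w_0,\G,c_1,\eps$ and the Haar measures.
\end{theorem}

The second bound follows from the first because $\ell\ge 2n/3$. We do not assume that $\pi$ or $\sigma$ consists of Hecke eigenforms, and the parameters may be close to the walls. For unitary groups the Ichino--Ikeda formula \cite{BCZ} gives a bound for $L$-functions, deduced in Appendix~\ref{app}.

\begin{cor}\label{L-cor}
In the unitary case, let $(\Pi,\Sigma)$ run over locally distinguished pairs of everywhere tempered automorphic representations of $\mathbf G(\mathbb A)$ and $\mathbf H(\mathbb A)$, with bounded ramification away from $\infty$ in the sense of \cite[\S1.3]{Ne}. Assume that the components at $\infty$ satisfy (A1), (A2) and $T_\pi\ll T^{1-1/n}$. Then
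\[
L(1/2,\Pi_E\times\Sigma_E^\vee)\ll C^{\frac14-\frac1{112n}+\eps},\qquad C\asymp T^{2n(n+1)} .
\]
\end{cor}

In this range the corollary improves on \cite{Ne} for every $n$. For $n=10$, the saving $1/1125740$ becomes $1/1120$.

\subsubsection{The Frobenius form and the idea of the proof}
Let $I_x(v)=\phi_v(x)$ be the Frobenius functional at $x\in X$. Pairing the form $|I_x|^2$ with a positive smoothing operator $A=\sum v_i\otimes\bar v_i$ gives the function $[A](x)=\sum|\phi_{v_i}(x)|^2$. It satisfies
\begin{equation}\label{frob}
\begin{gathered}
\int_X[A]=\tr A,\qquad [\pi(g)A\pi(g)^{-1}](x)=[A](xg),\\
\CL(\pi,\sigma)\,\CH_\sigma(A)\le\int_Y[A].
\end{gathered}
\end{equation}
The last relation is \eqref{def-L} combined with Bessel's inequality.

We take $A$ localized on a small ball around a point $\xi\in T^{-1}\CO_{\pi,\sigma}$. As observed in \cite{NV}, $\xi$ is nearly nilpotent, and its centralizer is an approximate symmetry of the problem. We build this symmetry in by averaging $A$ over a polynomially long piece of the centralizer. The thickening of $Y$ from \cite{BR1} then reduces the problem to counting points of $\G w_0$ near a long orbit of the centralizer in $V$.

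As in \cite{Re}, we next apply the split torus of an $\mathfrak{sl}_2$-triple, which costs nothing because $X$ is compact. The long orbit becomes a dilate of a bounded curved submanifold of $V$, of about half the dimension. We do not need this orbit to equidistribute. An upper bound for the number of points near it is enough, and we prove one by the differencing argument which Jarn\'ik \cite{Ja} used for convex curves. It gains a fixed power in each of $m$ directions. The difficulty is that the curvature can degenerate. It is given by Hankel matrices, and we control the degenerate directions by the theorem of Adamyan, Arov and Krein \cite{AAK}.

\subsubsection{Remarks}
(1) One should not expect a saving larger than linear in $n$ without a Hecke assumption. The coefficients in a family of \cite{NV} add up to $\asymp T^d$. A family of discrete series has only $O(T^{{\rm rk}\,H})$ isomorphism classes, and by multiplicity one the contribution of each class is carried by a single copy of it in $L^2(Y)$. This remark is not used below. The constant $1/56$ has not been optimized.

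(2) Our method says nothing when $T_\pi\asymp T$, a range covered by Theorem~\ref{Ne-thm}. For the smallest groups much better exponents are known, e.g.\ \cite{BR2}. We do not prove the conjectures of \cite{Re} themselves.

\section{Operator calculus, stability and centralizers}

It is enough to prove Theorem~\ref{main-thm} along a subsequence of an arbitrary sequence of pairs $(\pi,\sigma)$ with $T\to\infty$. All limits below are taken along such a sequence, and implied constants do not depend on $T$. We may assume $\eps<1/100$. Put $\ph=1/T$ and
\begin{gather*}
R=\min\big\{T^{1/56-\eps/m},\ (T/T_\pi)^{\ell/20}\big\},\\
q=R^5,\qquad \tau=q^{2/\ell},\qquad r=R^{-8},\qquad \delta=\tfrac12-\tfrac\eps m .
\end{gather*}
We have to prove that $\CL(\pi,\sigma)\ll\ph^{-d}R^{-m}$. The choices give
\begin{equation}\label{params}
R\to\infty,\qquad \tau^2\le T/T_\pi,\qquad q^4\ph^\delta=o(r),\qquad q^\rho=\tau^d .
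\end{equation}
We write $g\cdot\xi=g\xi g^{-1}$, and $B_r\subset G$ for the ball of radius $r$ around $1$ in a left invariant Riemannian metric.

\subsection{Operator calculus}\label{calc}
An element $\xi\in\fg$ is \emph{stable} if $\xi$ and $\xi_H$ have no common eigenvalue, with the above convention on the forced zero. We use the following results of \cite{NV}.

\smallskip
(S) (\S\S14, 17.) Stable elements are regular. The map sending $\xi$ to the invariants of $(\xi,\xi_H)$ makes the set of stable elements a principal $H$-bundle over a union of connected components of the set of stable pairs of invariants. In particular, $H$ acts on it freely and properly.
\smallskip

Call an $\ph$-dependent symbol $a$ \emph{admissible} if it is supported in a fixed compact set of stable elements and $|\partial^\gamma a|\ll_\gamma\ph^{-\delta|\gamma|}$. Then $\Op(a)$ is a smoothing operator on $\pi$, self-adjoint if $a$ is real. Call an error \emph{negligible} if it can be made $O(\ph^N)$, for any prescribed $N$, in any prescribed seminorm on smoothing operators. The functionals $\tr$ and $\CH_\sigma$ are bounded by such seminorms, uniformly in $\pi$ and $\sigma$ (\S\S12, 18). For admissible $a$ the following hold, uniformly in $\pi$ and $\sigma$.

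\begin{enumerate}
\item[(O1)] (\S\S4--8.) Up to a negligible error for large $J$,
\[
\Op(a)^2=\Op\Big(\sum_{j<J}\ph^j\,a\star^ja\Big).
\]
Here $a\star^0a=a^2$, and $\star^j$ is a bidifferential operator with polynomial coefficients, of order at most $j$ in each argument.
\item[(O2)] (\S5.5.) If $\|\Ad g\|\ll\ph^{-1/2}$, then $\pi(g)\Op(a)\pi(g)^{-1}=\Op(g\cdot a)$ up to a negligible error.
\item[(O3)] (\S12.) If $\CO_\pi$ is regular, the expansion of Kirillov's formula gives
\[
\tr\Op(a)\ll_N\ph^{-d}\,\omega(\ph\CO_\pi\cap\operatorname{supp}a)+\ph^N,
\]
where $\omega$ is the symplectic measure.
\item[(O4)] (\S19.) If $\ph\CO_{\pi,\sigma}=H\cdot\xi$ with $\xi$ stable, then
\[
\CH_\sigma(\Op(a))=\int_Ha(u\cdot\xi)\,du+O(\ph^{1-2\delta}).
\]
\end{enumerate}

\subsection{Renormalization}
By (A1), (A2) and (S), we have $\ph\CO_{\pi,\sigma}=H\cdot\xi$ with $\xi$ in a fixed compact set of stable elements. The eigenvalues of $\xi$ are $O(\tau^{-2})$ by \eqref{params}. Passing to a subsequence, we may assume that $\xi\to e$, where $e$ is stable and regular nilpotent.

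\begin{lemma}\label{trans}
Let $u\in H$. If $\eta$ and $u\cdot\eta$ are both within $O(r)$ of $\xi$, then $u\in B_{O(r)}$.
\end{lemma}

\begin{proof}
Both points tend to $e$, so $u\to1$ because the action is proper and free. The stabilizer of $e$ in ${\rm Lie}(H)$ is zero, so $|u\cdot\eta-\eta|\gg{\rm dist}(u,1)$.
\end{proof}

\begin{lemma}\label{renorm}
There are elements $t\in G$ with $\|t^{\pm1}\|\ll q$ on $V$ such that:
\begin{enumerate}
\item $\xi':=\tau\,t^{-1}\cdot\xi$ tends to $e$, and its eigenvalues are $O(\tau^{-1})$;
\item $w_1:=q^{-1}t^{-1}w_0$ tends to a vector $w_*$ for which $E_\infty[e]w_*$ has real codimension $\rho-m$ in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,D,f)$ with $[D,e]=2e$. The slice $e+\fg^f$ is transversal to the orbit of $e$, and the invariant polynomials give coordinates on it \cite{Ko}. Hence $\xi=g_0\cdot\xi_0$ with $\xi_0$ in the slice and $g_0\to1$. Put $t=g_0\tau^{D/2}$. The extreme weights of $D$ on $V$ are $\pm\ell$, so $\|t^{\pm1}\|\ll q$.

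The map $\eta\mapsto\tau\,(\tau^{-D/2}\cdot\eta)$ preserves the slice. So $\xi'$ lies in the slice and has eigenvalues $O(\tau^{-1})$. This proves (1).

The vectors $w_1$ tend to the component $w_*$ of $w_0$ of weight $-\ell$. The weight spaces $V_{\ell}$ and $V_{-\ell}$ are dual free $E_\infty$-modules of rank one. Suppose that $w_*$ does not generate $V_{-\ell}$. Then some $0\ne v\in V_\ell$ is orthogonal to $w_0$. This vector is isotropic, and $e_Hv=0$. In the orthogonal case the generalized kernel of $e_H$ is non-degenerate, so it has dimension at least two. In all cases $e_H$ has an unforced zero eigenvalue, contrary to (A2).

Thus $E_\infty[e]w_*$ is the submodule generated by $V_{-\ell}$. This is all of $V$, except that for even orthogonal $G$ it omits the Jordan block of size one.
\end{proof}

\subsection{The centralizer}
We define equivariant homogeneous polynomial maps $Z_0,\dots,Z_{\rho-1}:\fg\to\fg$.
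\begin{itemize}
\item In the unitary case, fix $\iota\in E_\infty$ with $\bar\iota=-\iota$ and $\iota^2=\pm1$, and put $Z_i(\eta)=\iota(\iota\eta)^i$.
\item In the orthogonal case, put $Z_i(\eta)=\eta^{2i+1}$ for $i<m$. If $\rho=m+1$, let $Z_m$ be the gradient of the Pfaffian.
\end{itemize}
Up to scalars these are the gradients of basic invariants. At a regular $\eta$ they therefore form a basis of the abelian algebra $\fg_\eta$ \cite{Ko}. Their degrees $d_i$ satisfy $\sum d_i=d$.

For $z$ in a small fixed cube $\Omega=[-c_0,c_0]^\rho$, put
\begin{align*}
s'(z)&=\exp\sum z_iZ_i(\xi'),\\
s(z)&=t\,s'(z)\,t^{-1}=\exp\sum z_i\tau^{d_i}Z_i(\xi).
\end{align*}
The elements $s'(z)$ are bounded. The elements $s(z)$ fix $\xi$ and satisfy $\|\Ad s(z)\|\ll q^4$.

\begin{lemma}\label{overlap}
For every $x\in G$, the set of $z\in\Omega$ with $x\in HB_rs(z)$ has measure $O(r^\rho\tau^{-d})$.
\end{lemma}

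\begin{proof}
Let $x=ugs(z)=u'g's(z')$ be two such factorizations. Then $g\,s(z-z')\,g'^{-1}$ lies in $H$ and takes $g'\cdot\xi$ to $g\cdot\xi$. By Lemma~\ref{trans}, $s(z-z')\in B_{O(r)}$.

The matrix $\sum(z_i-z_i')\tau^{d_i}Z_i(\xi)$ is conjugate to one of norm $O(c_0)$, and $\exp$ is injective on matrices with small eigenvalues. Hence this matrix is $O(r)$. Since the $Z_i(e)$ are independent, $|z_i-z_i'|\ll r\tau^{-d_i}$ for all $i$.
\end{proof}

To treat both cases together, put $\iota=\xi'$ in the orthogonal case, and $\zeta=\iota\xi'$ in both cases. Then $Z_i(\xi')=\iota\zeta^i$ for $i<m$. Let $(\cdot,\cdot)$ be the real symmetric form on $V$ given by the quadratic form, or by the trace of the Hermitian form. Elements of $\fg$, including $\iota$, are skew for this form, and $\zeta$ is symmetric. Since $\zeta$ tends to a nilpotent matrix, $\|\zeta^k\|\ll2^{-k}$ uniformly in $k\geq 0$.

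\begin{lemma}\label{rec}
There are real numbers $A_{ik}\ll2^{-k}$ such that, for all $k\ge0$,
\[
\iota\zeta^k=\sum_{i<m}A_{ik}\,\iota\zeta^i+O(2^{-k}R^{-5}).
\]
\end{lemma}

\begin{proof}
We first find a monic real polynomial $P$ of degree $m$, with roots tending to zero, such that $\iota P(\zeta)=O(R^{-5})$. If $\rho=m$, the Cayley--Hamilton theorem gives one with $\iota P(\zeta)=0$. If $\rho=m+1$, write the characteristic polynomial of $\xi'$ as $\lambda^2P(\lambda^2)+\det\xi'$. Then $\iota P(\zeta)$ is, up to sign, the adjugate of $\xi'$. The determinant is a constant times $\Pf^2$, so the adjugate is a constant times $\Pf(\xi')Z_m(\xi')$. This is $O(\tau^{-m-1})$, and $\tau^m=R^5$.

Now divide: $\lambda^k=P(\lambda)Q_k(\lambda)+\sum_{i<m}A_{ik}\lambda^i$. We have
\[
Q_k(\lambda)=\frac1{2\pi i}\oint_{|\mu|=1/2}\frac{\mu^k\,d\mu}{P(\mu)(\mu-\lambda)}\qquad(|\lambda|<1/2).
\]
This shows that $A_{ik}$ and $Q_k(\zeta)$ are $O(2^{-k})$.
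\end{proof}

\section{Proof of Theorem \ref{main-thm}}

\subsection{Counting problem}
A subset of $V$ is \emph{separated} if distances between its distinct points are $\gg1$. The set $\G w_0-\G w_0$ is separated, since it lies in a lattice over the integers of $F$ and is bounded at the other real places.

The manifold $q\,s'(\Omega)w_1$ has volume $\asymp q^\rho$. The next proposition therefore saves a factor $R^m$ over the trivial bound.

\begin{proposition}\label{count}
Let $\CW\subset V$ be a set for which $\DD=\CW-\CW$ is separated. The number of points of $\CW$ within $O(R^{-3})$ of $q\,s'(\Omega)w_1$ is $O(q^\rho R^{-m})$.
\end{proposition}

\begin{proof}
For $v\in V$, $z\in\Omega$ and $k\ge0$ put
\[
\alpha_k(v,z)=(v,\zeta^ks'(z)w_1),\qquad \beta_k(v,z)=(v,\iota\zeta^ks'(z)w_1).
\]

\emph{Step 1: differencing.} Cut $\Omega$ into cubes of side $\asymp R^{-4}$. Assign each point being counted to a cube containing a parameter of a nearby point of the manifold. Suppose that $w,w'$ are assigned to the same cube, and let $z$ be any point of that cube. Since $qR^{-8}=R^{-3}$, Taylor's formula gives
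\[
v:=w-w'=qZs'(z)w_1+O(R^{-3}),\qquad Z\in\fg_{\xi'},\quad |Z|\ll R^{-4}.
\]
Each $\zeta^kZ$ is skew, so the main term contributes nothing to $\alpha_k(v,z)$. Hence, for a constant $C_0$,
\begin{equation}\label{tangent}
|v|\le C_0R,\qquad |\alpha_k(v,z)|\le C_0R^{-3}\quad\text{for all }k\ge0 .
\end{equation}
Let $N(z)$ be the number of $v\in\DD$, including $v=0$, which satisfy \eqref{tangent}. A cube receives at most $N(z)$ points, for every $z$ in it. The total count is thus $O(R^{4\rho}\int_\Omega N)$. It remains to show that
\begin{equation}\label{goal}
\int_\Omega N(z)\,dz\ll R^{\rho-m}.
\end{equation}
If $\rho=m+1$, we prove this for each fixed value of $z_m$. Replacing $\DD$ by the separated set $\exp(-z_mZ_m(\xi'))\DD$ and enlarging $C_0$, we may take $z_m=0$. So from now on $z\in[-c_0,c_0]^m$.

Consider the infinite Hankel matrix $\mathsf H=(\beta_{i+k}(v,z))_{i,k\ge0}$, a compact operator on $\ell^2$. Say that $(v,z)$ has \emph{type $j$} if \eqref{tangent} holds and $\mathsf H$ has exactly $j$ singular values greater than $1$.

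Let $\mathsf H_m$ be the upper left $m\times m$ block of $\mathsf H$, and let $\mathsf A=(A_{ik})$. Applying Lemma~\ref{rec} twice gives
\[
\mathsf H=\mathsf A^{\!\top}\mathsf H_m\mathsf A+O(R^{-4}),\qquad\|\mathsf A\|\ll1,
\]
in operator norm. So for a pair of type $j$, the matrix $\mathsf H_m$ has $j$ singular values $\gg1$. In particular $j\le m$.

\emph{Step 2: for a given $v$, the set of $z$ with $(v,z)$ of type $j$ has measure $O(R^{-3j})$.} We have $\partial\alpha_k/\partial z_i=\beta_{i+k}$. Thus $\mathsf H_m$ is the Jacobian matrix of $z\mapsto(\alpha_0,\dots,\alpha_{m-1})$. At every point of the set in question, one of its $j\times j$ minors is $\gg1$ in absolute value.

Fix that minor and the remaining $m-j$ variables. We obtain a map from a cube in $\br^j$ to $\br^j$. On our set its Jacobian is $\gg1$ and its values lie in a cube of volume $O(R^{-3j})$. After division by $R$, the map belongs to a real analytic family with parameters $(\xi',w_1,v/R)$ in a compact set. By Gabrielov's theorem \cite[Theorem 3.14]{BM}, the number of isolated points in its fibres is uniformly bounded. The change of variables formula gives the claim.

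\emph{Step 3: there are $O(R^{3j+\rho-m})$ vectors $v\in\DD$ for which some $(v,z)$ has type $j$.} We use the theorem of Adamyan, Arov and Krein (\cite{AAK}, \cite[Chapter 4]{Pe}). It states that the distance from a compact Hankel operator to the Hankel operators of rank at most $j$ equals its $(j+1)$-st singular value, and is attained at a unique operator. By uniqueness, the approximant of a real operator is real.

Hence $\mathsf H$ is within distance $1$ of a real Hankel matrix of rank at most $j$. Let $U\subset\ell^2$ be the column space of that matrix. Then $\dim U\le j$, and $U$ is stable under the shift $(\mathsf S\beta)_k=\beta_{k+1}$. Comparing first columns, we see that the sequence $\beta(v,z)$ is within $O(1)$ of $U$ in the sup norm. By \eqref{tangent}, so is $\alpha(v,z)$.

We now move from $z$ to $0$. Since $\iota^2$ equals $\pm1$ or $\zeta$, we can write
\[
s'(z)^{-1}=f_1(\zeta)+\iota f_2(\zeta),\qquad \iota s'(z)^{-1}=f_3(\zeta)+\iota f_4(\zeta),
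\]
where the $f_i$ are real power series whose coefficients have bounded $\ell^1$ norm. Consequently
\begin{align*}
\alpha(v,0)&=f_1(\mathsf S)\alpha(v,z)+f_2(\mathsf S)\beta(v,z),\\
\beta(v,0)&=f_3(\mathsf S)\alpha(v,z)+f_4(\mathsf S)\beta(v,z).
\end{align*}
Both sequences are therefore within $O(1)$ of $U$.

All elements of $U$ satisfy one monic linear recurrence of order $j$. Let $\mathcal C_j\subset\br^{2m+2}$ be the set of initial segments, with indices $0\le k\le m$, of pairs of sequences that satisfy a common monic recurrence of order $j$. This is a fixed semialgebraic cone. It has dimension at most $3j$, being a polynomial image of $\br^{3j}$. We have shown that
\[
\Lambda(v)=(\alpha_k(v,0),\beta_k(v,0))_{0\le k\le m}
\]
has size $O(R)$ and lies within $O(1)$ of $\mathcal C_j$. The set of such points is covered by $O(R^{3j})$ unit balls \cite[Chapter 5]{YC}.

By Lemma~\ref{renorm}(2), the linear maps $\Lambda$ converge to a map whose kernel has dimension $\rho-m$. So the part of $\{|v|\le C_0R\}$ which $\Lambda$ sends into a given unit ball is covered by $O(R^{\rho-m})$ unit balls. Each of these contains $O(1)$ points of $\DD$. This proves the claim.

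Steps 2 and 3 give $\int N\ll\sum_{j\le m}R^{3j+\rho-m}R^{-3j}$, which is \eqref{goal}.
\end{proof}

\subsection{Thickening the cycle}
From now on $g$ is uniformly distributed in $B_r$, and $s=s(z)$ with $z$ independent of $g$ and uniformly distributed in $\Omega$. We write $\EE$ and $\PP$ for expectation and probability.

\begin{proposition}\label{global}
For every integrable $\Phi\ge0$ on $X$,
\[
\EE\int_Y\Phi(ygs)\,dy\ll r^{\dim H-2d}\,R^{-m}\int_X\Phi .
\]
\end{proposition}

\begin{proof}
The integral $\int_H1_{B_r}(u^{-1}x)\,du$ is $O(r^{\dim H})$ and vanishes unless $x\in HB_r$. Hence the left side is
\[
\ll r^{\dim H-\dim G}\int_{\G_H\backslash G}\Phi(x)\,\PP(x\in HB_rs)\,dx .
\]
We apply Lemma~\ref{overlap} and fold the integral onto $X$. Since $\dim G=2d+\rho$, we obtain the bound
\[
\ll r^{\dim H-2d}\,\tau^{-d}\int_X\Phi(x)\,\nu(x)\,dx,
\]
where $\nu(x)$ is the number of $\gamma\in\G_H\backslash\G$ with $\gamma x\in HB_rs(\Omega)$.

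Distinct such $\gamma$ give distinct vectors
\[
(xt)^{-1}\gamma^{-1}w_0\in s'(\Omega)\,t^{-1}B_rw_0 .
\]
Here $t^{-1}B_rw_0$ lies within $O(qr)=O(R^{-3})$ of $qw_1$. Since $X$ is compact, $xt=\gamma_1g_1$ with $\gamma_1\in\G$ and $g_1$ in a fixed compact set. The vectors above thus belong to $\CW=g_1^{-1}\G w_0$, whose difference set is separated uniformly in $x$ and $t$. Proposition~\ref{count} gives $\nu(x)\ll q^\rho R^{-m}=\tau^dR^{-m}$.
\end{proof}

\subsection{The test operator}

\begin{proposition}\label{local}
There is a non-zero positive smoothing operator $A_0$ on $\pi$ such that $A=\EE\,\pi(gs)A_0\pi(gs)^{-1}$ satisfies
\[
\CH_\sigma(A)\gg\ph^d\,r^{\dim H-2d}\,\tr A_0 .
\]
\end{proposition}

\begin{proof}
We use symbols on a box which is essentially preserved by all $s(z)$. Put
\[
L(\eta)=\ph^{-\delta}q^{-2}\;t^{-1}\cdot(\eta-\xi).
\]
The linear part of $L$ has norm $O(\ph^{-\delta})$. Its inverse has norm $O(q^4\ph^\delta)$, which is $o(r)$ by \eqref{params}. Moreover,
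\begin{equation}\label{L-eq}
L(s(z)\cdot\eta)=s'(z)\cdot L(\eta).
\end{equation}
Fix a real $\psi\in C_c^\infty(\fg)$ equal to $1$ near $0$. Put $a=\psi\circ L$ and $A_0=\Op(a)^2$.

By (O1), $A_0=\Op(\kappa\circ L)$ up to a negligible error. Here $\kappa$ is supported in $\operatorname{supp}\psi$, and $\kappa=\psi^2+O(\ph^{1-2\delta})$ together with all derivatives. By \eqref{L-eq}, the symbols $s\cdot(\kappa\circ L)$ are admissible uniformly in $s$. They are supported in a box $\CB=\{|L(\eta)|\le C_1\}$, which lies within $o(r)$ of $\xi$.

The map $\eta\mapsto\tau\,t^{-1}\cdot\eta$ multiplies symplectic volumes of regular orbits by $\tau^d$. It equals $\eta\mapsto\xi'+\theta L(\eta)$, where $\theta=\tau q^2\ph^\delta\le q^4\ph^\delta\to0$. Near $e$, the orbits are the fibres of the submersion given by the invariants, and $\omega$ has a smooth positive density on them. Put $v_0=\tau^{-d}\theta^{2d}\ge\ph^d$. For every fibre $\CO$ and every $s$ we get
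\begin{equation}\label{vol}
\omega(\CO\cap\CB)\ll v_0,\qquad \int_{G\cdot\xi}(s\cdot a^2)\,d\omega\gg v_0 .
\end{equation}
In particular, $\tr A_0\ll\ph^{-d}v_0$ by (O3). It therefore suffices to prove
\[
\CH_\sigma(A)\gg M:=r^{\dim H-2d}\,v_0 .
\]

Let $u$ be uniformly distributed in a fixed small ball in $H$, independently of $g$ and $s$. Put
\[
b=\EE\,(ugs)\cdot(\kappa\circ L),\qquad b_0=\EE\,(ugs)\cdot a^2 .
\]
The form $\CH_\sigma$ is $H$-invariant and $\|\Ad s\|\ll q^4\le\ph^{-1/2}$. So (O2) gives $\CH_\sigma(A)=\CH_\sigma(\Op(b))+o(M)$.

We claim that
\begin{equation}\label{prob}
\PP\big((ug)^{-1}\cdot\eta\in\CB\big)\ll M\qquad\text{for all }\eta\in\fg .
\end{equation}
The event forces $u^{-1}\cdot\eta=\xi+O(r)$. By Lemma~\ref{trans}, this has probability $O(r^{\dim H})$. For each such $u$, the law of $g^{-1}u^{-1}\cdot\eta$ has density $O(r^{-2d})$ with respect to $\omega$, because orbit maps at points near $e$ are uniformly submersive. Now \eqref{vol} gives \eqref{prob}.

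It follows that $b/M$ is admissible and that $b-b_0=O(\ph^{1-2\delta}M)$. By (O4) and properness of the action of $H$,
\[
\CH_\sigma(A)=\int_H\EE\,(s\cdot a^2)(g^{-1}u'\cdot\xi)\,du'+o(M).
\]
The integrand is non-negative, so we may restrict to $u'\in H\cap B_{r/2}$. For such $u'$, the element $g^{-1}u'$ is uniformly distributed in a set containing $B_{r/2}$. The law of $g^{-1}u'\cdot\xi$ then has density $\gg r^{-2d}$ on $G\cdot\xi\cap\CB$, as $\CB$ lies within $o(r)$ of $\xi$. By \eqref{vol}, the integral is $\gg r^{\dim H}r^{-2d}v_0=M$.
\end{proof}

\subsection{Conclusion}
Proposition~\ref{local} shows that $\CH_\sigma\ne0$. We apply \eqref{frob} and then Proposition~\ref{global} with $\Phi=[A_0]$:
\[
\CL(\pi,\sigma)\,\CH_\sigma(A)\le\EE\int_Y[A_0](ygs)\,dy\ll r^{\dim H-2d}R^{-m}\tr A_0 .
\]
Comparing with Proposition~\ref{local} gives $\CL(\pi,\sigma)\ll\ph^{-d}R^{-m}$. \qed

\appendix
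\section{From periods to $L$-functions}\label{app}

We prove Corollary~\ref{L-cor}. Write $\Pi=\pi\otimes\Pi'$, where $\pi$ is the component at $\infty$, and let $\sigma$ be the component of $\Sigma$ at $\infty$. Let $G'$ be the product of the compact groups at the other real places.

We take two facts from \cite{Ne}. First, bounded ramification provides a fixed compact open subgroup $K\subset\mathbf G(\mathbb A_f)$ and a $K$-invariant unit vector $v'\in\Pi'$ whose normalized relative character away from $\infty$ is $\gg1$. Second, the Ichino--Ikeda formula \cite{BCZ} and temperedness give
\[
L(1/2,\Pi_E\times\Sigma_E^\vee)\ll T^\eps\CL(\Pi,\Sigma),
\]
where $\CL(\Pi,\Sigma)$ is the adelic branching coefficient \cite[\S1.3]{Ne}.

Let $A'$ be the orthogonal projection onto the $G'$-span of $v'$. It has bounded rank. With $A_0$ and $A$ as in Proposition~\ref{local}, Bessel's inequality gives
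\[
\CL(\Pi,\Sigma)\,\CH_\sigma(A)\ll\EE\int_{\mathbf H(F)\backslash\mathbf H(\mathbb A)}\Phi(ygs)\,dy,\qquad\Phi=[A_0\otimes A'] .
\]
The function $\Phi$ is non-negative and $G'K$-invariant, and its total integral is $O(\tr A_0)$.

Modulo $G'K\cap\mathbf H(\mathbb A)$, the domain of integration is a fixed finite union of spaces $(\G_i\cap H)\backslash H$. Here $\G_i=\mathbf G(F)\cap u_iKu_i^{-1}$ with $u_i\in\mathbf H(\mathbb A_f)$. The $i$-th space maps into the component $\G_i\backslash G$ of $\mathbf G(F)\backslash\mathbf G(\mathbb A)/G'K$. We apply Proposition~\ref{global} to each $\G_i$, and then Proposition~\ref{local}. This gives
\[
\CL(\Pi,\Sigma)\ll T^{n(n+1)/2-(n+1)/56+\eps}.
\]
Since $C\asymp T^{2n(n+1)}$, the corollary follows. \qed

\end{document}
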